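\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,url}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\frg}{\mathfrak{g}}
\newcommand{\frm}{\mathfrak{m}}
\newcommand{\fro}{\mathfrak{o}}
\DeclareMathOperator{\GL}{GL}
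\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Trd}{Trd}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\qgr}{qgr}
\DeclareMathOperator{\coh}{coh}
\newenvironment{proofof}[1]{\begin{proof}[\textbf{\upshape Proof of #1}]}{\end{proof}}

\begin{document}
\title{Noncommutative projective 3-spaces and quartic threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a 15-dimensional irreducible component of the moduli of noncommutative $\PP^3$'s. Its general member has exactly 20 point modules and is described by a sheaf of maximal orders of degree 4 over a quartic threefold. For a very general member the quartic has isolated singularities and the Brauer class of the order is unramified of order 4, so these threefolds are new examples of Artin--Mumford type. The family contains a 6-dimensional component of the moduli of connected graded AS-regular algebras of dimension 4.
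\end{abstract}

\maketitle

\section{Introduction}\label{sec: introduction}
Noncommutative projective planes were classified by means of their point modules \cite{ATV,BP}, but no classification of noncommutative $\PP^3$'s is known. One obstacle is that points become scarce. As Van den Bergh observed, six general quadratic relations in four variables vanish at just 20 points of $\PP^3\times\PP^3$ (see \cite{VVW,Van}). One would therefore like to know which regular algebras have 20 point modules, and what geometry lies behind them. The standard examples are graded Clifford algebras \cite{LeB}, their skew analogues \cite{CV}, and the cocycle twists of Sklyanin algebras studied by Davies \cite{Dav} and by Chirvasitu and Smith \cite{CS}. The Clifford algebras have 9 moduli and the twists have 2. In this paper we find a family with 15 moduli, and show that its geometry is that of a new class of Fano threefolds.

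We use the term noncommutative $\PP^3$ in the sense of Bondal and Polishchuk \cite{BP}, that is, for an AS-regular $\Z$-algebra with the Hilbert function of $\PP^3$. Such an algebra $A(w)$ is determined by a tensor $w\in V^{\otimes4}$, where $V=\C^4$, and the admissible tensors lie in a scheme $\calW$ on which $\GL(V)^4$ acts by change of basis. The definitions are given in \S\ref{subsec: ncP3}. Our first result is the following.

\begin{theorem}\label{thm: A}
The scheme $\calW$ has an irreducible component $\calN$ with 15 moduli such that, for general $w\in\calN$:
\begin{itemize}
\item[(i)] $A(w)$ is a noetherian noncommutative $\PP^3$;
\item[(ii)] $A(w)$ has exactly 20 point modules, and no non-zero cubic vanishes on all of them;
\item[(iii)] $A(w)$ is finite over its centre, which is the homogeneous coordinate ring of a quartic threefold $Y\subset\PP^4$;
\item[(iv)] $\qgr A(w)\simeq\coh(\calA)$, where $\calA$ is a sheaf of maximal orders on $Y$ in a division algebra of degree 4.
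\end{itemize}
\end{theorem}

There is a classical model for this statement. A general graded Clifford algebra on four generators gives a quaternion order over the double solid of Artin and Mumford \cite{AM}, and the class of that order is their obstruction to rationality (see \cite{IK,AE}). Our second result shows that the quartics above carry an obstruction of order 4.

\begin{theorem}\label{thm: B}
For very general $w\in\calN$ the quartic $Y$ has isolated singularities, and the class of $\calA$ extends to an element of order 4 in the Brauer group of a resolution $\widetilde Y$. In particular, $H^3(\widetilde Y,\Z)$ has an element of order 4 and $Y$ is not stably rational. These quartics depend on 15 moduli.
\end{theorem}

The other Fano threefolds with isolated singularities and an Artin--Mumford obstruction that we know of are double covers with classes of order 2 \cite{AM,IKP,Kuz}. The quartics used by Colliot-Th\'el\`ene and Pirutka to prove that a very general quartic threefold is not stably rational are singular along a line \cite{CTP}.

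The component $\calN$ also contains connected graded algebras. Call a Koszul AS-regular algebra with Hilbert series $(1-t)^{-4}$ a \emph{quantum $\PP^3$}.

\begin{theorem}\label{thm: C}
The cyclically invariant tensors in $\calN$ give a 6-dimensional irreducible component of the moduli of quantum $\PP^3$'s. Its general member is a noetherian, Auslander regular, Cohen--Macaulay domain with a finite point scheme. It is not a Zhang twist of a graded Clifford algebra or of one of the algebras of \cite{Dav}.
\end{theorem}

Pym classified the Calabi--Yau deformations of the polynomial ring in four variables \cite{Pym}. Davies pointed out that his own algebras deform a cocycle twist of that ring in which some generators anticommute, and asked for an analogue of Pym's theorem in that setting. We go one step further and deform a cocycle twist in which the generators commute up to fourth roots of unity. Its centre defines the toric quartic $y^4=X_0X_1X_2X_3$, which is singular along six lines. There are 18 first-order deformations supported on these lines, and the main difficulty is to prove that they are unobstructed. We do this with a dimension count that starts from a configuration of 20 points in $\PP^3$ having two different determinantal descriptions. We then show that the centre survives the deformation, because the Hamiltonian vector fields that measure its failure to do so must fix the point modules.

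The idea of deforming a skew polynomial ring along its coordinate lines is due to Matviichuk, Pym and Schedler \cite{MPS}. In a local setting it goes back to the study of orbifolds with discrete torsion \cite{VW,BL}. Many components of the moduli of quantum $\PP^3$'s are listed in \cite{BILN}, and Ingalls has recently classified the Koszul AS-regular domains of dimension 4 whose Nakayama automorphism has distinct eigenvalues \cite{Ing}. The algebras in Theorem \ref{thm: C} have scalar Nakayama automorphism, a case which is excluded there. A companion paper on graded components through skew polynomial rings is announced in \cite{Ing}. We have not seen it, and it may overlap with Theorem \ref{thm: C}.

We do not obtain a full classification. In particular, we do not know whether every noncommutative $\PP^3$ satisfying Theorem \ref{thm: A}(ii) belongs to $\calN$.

\subsection{Contents}
In \S\ref{sec: background} we define noncommutative $\PP^3$'s and introduce the cocycle twist that we will deform. Point modules and the configuration of 20 points are studied in \S\ref{sec: points}, and the component $\calN$ is constructed in \S\ref{sec: deformations}. Theorems \ref{thm: A}, \ref{thm: B} and \ref{thm: C} are then proved in \S\ref{sec: centre}, \S\ref{sec: brauer} and \S\ref{sec: graded} respectively.

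\subsection{Notation}
We work over $\C$ and fix $\zeta$ with $\zeta^2=-1$. The vector space $V$ has basis $x_0,\dots,x_3$, its dual is $U$, and $\Gr$ is the Grassmannian of 6-dimensional subspaces of $V\otimes V$. We put $G=\GL(V)^4$ and write $\frg$ for its Lie algebra. \emph{Weights} are taken with respect to the diagonal torus of $\GL(V)$, so that $x_k$ has weight $e_k\in\Z^4$. When the indices $i,j,k,l$ occur together they are a permutation of $0,1,2,3$. A property holds for a \emph{general} (respectively \emph{very general}) point if it holds outside one (respectively countably many) proper closed subsets.

\section{Background}\label{sec: background}

\subsection{Noncommutative $\PP^3$'s}\label{subsec: ncP3}
Define $\rho(v_0\otimes v_1\otimes v_2\otimes v_3)=v_1\otimes v_2\otimes v_3\otimes v_0$. For $w\in V^{\otimes4}$ and $m\in\Z/4$, let $R_m=R_m(w)\subset V^{\otimes2}$ be spanned by the contractions of $\rho^mw$ in its last two factors, and let $K_m\subset V^{\otimes3}$ be spanned by the contractions in its last factor. We write $\calW\subset V^{\otimes 4}$ for the locally closed determinantal subscheme on which $\dim R_m=6$ and $\dim K_m=4$ for all $m$.

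Consider the quiver with vertices $\Z/4$ and with space of arrows $V$ from $m$ to $m+1$. For $w\in\calW$, let $A=A(w)$ be its path algebra modulo the relations $R_m$ at the vertex $m$. Paths are read from left to right, $A$ is graded by path length, and $1_m$ denotes the idempotent at $m$. The orbits of $G$ on $\calW$ correspond to the isomorphism classes of these algebras, where isomorphisms are required to fix the vertices.

\begin{defn}
The tensor $w$ is \emph{regular}, and $A$ is a \emph{noncommutative $\PP^3$}, if for every $m$ the Koszul complex
\begin{equation}\label{eq: koszul}
0\to 1_{m+4}A\to K_m\otimes 1_{m+3}A\to R_m\otimes 1_{m+2}A\to V\otimes 1_{m+1}A\to 1_mA\to\C\to0
\end{equation}
is exact.
\end{defn}

In this case $A$ is Koszul of global dimension 4 and $\dim 1_mA_n=\binom{n+3}{3}$. It is AS-Gorenstein, since the duals of the complexes \eqref{eq: koszul} are the left Koszul complexes. Thus $A$ is a $\Z$-algebra of the kind studied in \cite{BP}, wrapped around a cyclic quiver. Accordingly, by a graded module we mean a graded right module $M$ with $M_n=M_n1_n$ for all $n$, and $\qgr A$ is the category of finitely generated graded modules modulo the finite-dimensional ones.

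Every quantum $\PP^3$ has a twisted superpotential $w$ \cite{BSW}. This tensor is regular and $A(w)$ is the associated $\Z$-algebra. Conversely, if $w$ is regular and $\rho w=w$, then $S(w):=TV/(R_0)$ is a quantum $\PP^3$ with Nakayama automorphism $-1$, and it has the same graded modules as $A(w)$.

We will need the following form of Drinfeld's deformation principle \cite{Dri}.

\begin{lemma}\label{lem: flat}
Let $\calO$ be a noetherian local $\C$-algebra and let $w\in\calW(\calO)$ have regular reduction. Then the graded pieces of $A(w)$ are free $\calO$-modules and \eqref{eq: koszul} is exact over $\calO$.
\end{lemma}
\begin{proof}
Suppose that the claim holds in degrees less than $n$. In degree $n$ the four left-hand terms of \eqref{eq: koszul} form a complex of finite free $\calO$-modules, with cokernel $1_mA_n$. Its reduction is exact except at the right-hand end. Hence the same is true of the complex itself, and its cokernel is free.
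\end{proof}

\subsection{A cocycle twist of the polynomial ring}\label{subsec: twist}
Given scalars $q_{kl}=q_{lk}^{-1}$ with $q_{kk}=1$, let $R_q$ be spanned by the elements $r_{kl}=x_k\otimes x_l-q_{kl}x_l\otimes x_k$. For $\alpha\in\Z^4$ put $\chi_k(\alpha)=\prod_nq_{kn}^{\alpha_n}$, so that $x_kx^\alpha=\chi_k(\alpha)x^\alpha x_k$ in the quantum torus. Our base point is the choice
\begin{equation}\label{eq: q}
q_{01}=q_{02}=q_{03}=-1,\qquad q_{12}=q_{23}=q_{31}=\zeta,
\end{equation}
and we denote the associated objects by $R^\circ$, $S^\circ=TV/(R^\circ)$, and so on. For these parameters
\begin{equation}\label{eq: qprops}
\prod_nq_{kn}=-1\quad\text{for all }k,\qquad q_{ij}q_{jk}q_{ki}=\pm\zeta\quad\text{for all distinct }i,j,k.
\end{equation}
The superpotential $w^\circ$ of $S^\circ$ is a combination of the 24 words with distinct letters. Moving the letter $k$ from one end of a word to the other changes the coefficient by the factor $\prod_{n\ne k}(-q_{kn})=1$, so $\rho w^\circ=w^\circ$. The tensor $w^\circ$ is regular. We put $A^\circ=A(w^\circ)$ and $L=4\Z^4+\Z(1,1,1,1)$.

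\begin{lemma}\label{lem: toric}
The centre $Z^\circ$ of $A^\circ$ is isomorphic to the semigroup ring $\C[\N^4\cap L]$. It is generated by $X_k=x_k^4$ and $y=\sum_m(-1)^m1_mx_0x_1x_2x_3$, subject to one relation, which expresses $y^4$ as a non-zero multiple of $X_0X_1X_2X_3$. Furthermore:
\begin{itemize}
\item[(i)] each $1_mA^\circ$ is free of rank 256 over $\C[X_0,\dots,X_3]$;
\item[(ii)] $A^\circ$ is Azumaya over $Y^\circ=\Proj Z^\circ$ away from the six lines $X_i=X_j=0$, and its Brauer class has order 4.
\end{itemize}
\end{lemma}
\begin{proof}
A central element of weight $\alpha$ exists precisely when $4$ divides $\sum\alpha_n$ and $\chi_k(\alpha)$ is independent of $k$, and it is then unique up to a scalar. The equalities $\chi_1=\chi_2=\chi_3$ say that $\alpha_1-\alpha_2$, $\alpha_2-\alpha_3$ and $\alpha_3-\alpha_1$ are congruent modulo 4. Their sum is zero, so they are divisible by 4, and it follows that $\alpha\in L$. Conversely, every $\alpha\in L$ satisfies the conditions. This describes the centre, and (i) is clear.

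If $X_i,X_j$ and $X_k$ are inverted, then $A^\circ$ becomes a matrix ring over $1_0A^\circ1_0$. The latter ring is generated over the centre by $x_ix_k^3$ and $x_jx_k^3$, which commute up to $\pm\zeta$. It is therefore a symbol algebra of degree 4, and so is Azumaya. Its class has order 4, because $X_i/X_k$, $X_j/X_k$ and $y/X_k$ generate the function field of $Y^\circ$ freely.
\end{proof}

Finally, we recall some facts about an order $D$ in a central simple algebra of degree 4 over a normal affine domain $Z$; see \cite{DP}. The reduced trace $\Trd$ maps $D$ to $Z$. For each closed point $P\in\Spec Z$ there is a unique semisimple $D$-module $M_P$ of dimension 4 with character $\Trd(-)(P)$. Every simple module lying over $P$ is a summand of $M_P$, and $D$ is Azumaya at $P$ if and only if $M_P$ is simple.

\section{Point modules}\label{sec: points}

\subsection{Finite point schemes}
For $R\in\Gr$, let $\Gamma(R)\subset\PP(U)\times\PP(U)$ be the zero scheme of $R$. If it is finite then its length is $\binom63=20$. For $w\in\calW$ we write $\Gamma_m=\Gamma(R_m)$. A point module over $A(w)$ is given by a sequence $(p_m)_{m\geq0}$ with $(p_m,p_{m+1})\in\Gamma_m$ for all $m$. The next lemma holds over any algebraically closed extension of $\C$.

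\begin{lemma}\label{lem: periodic}
Suppose that every $\Gamma_m$ is finite. Then each $(a,b)\in\Gamma_0$ extends uniquely to a point module. If $(a,b)$ is a reduced point, the corresponding sequence has period dividing 4.
\end{lemma}
\begin{proof}
For $a,b\in U$ write $ab$ for the restriction of $a\otimes b$ to the appropriate $R_m$. The tensor $w$ defines perfect pairings between $R_m^*$ and $R_{m+2}^*$, with $\langle ab,cd\rangle=w(a,b,c,d)=\langle da,bc\rangle$. Suppose that $ab=0$. Then $Ua\subset R_3^*$ is orthogonal to $bU\subset R_1^*$. Both spaces have dimension at least 3, since $\Gamma_3$ and $\Gamma_1$ contain no lines, so both have dimension exactly 3. Thus there are unique points $c$ and $d$ with $bc=0$ and $da=0$. Repeating the argument proves the first claim.

If $(a,b)$ is reduced then $aU+Ub=R_0^*$. The element $cd$ is orthogonal to $aU$ because $da=0$, and to $Ub$ because $bc=0$. Hence $cd=0$.
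\end{proof}

Now let $q$ satisfy $q_{ij}q_{jk}q_{ki}\ne1$ for all distinct $i,j,k$. Then $\Gamma(R_q)$ is the union of six lines $E_{kl}$, where $E_{kl}$ is the locus on which only the coordinates $k$ and $l$ can be non-zero. We call a point of $E_{kl}$ \emph{interior} if both are non-zero. Let $R(\hbar)\in\Gr(\C[[\hbar]])$ deform $R_q$, and let $r_{ij}+\hbar\,\delta(r_{ij})+\cdots$ be an element of $R(\hbar)$ that lifts $r_{ij}$. The restriction of $\delta(r_{ij})$ to $E_{kl}$ is a binary quadratic form, which we denote by $f_{kl}$.

\begin{lemma}\label{lem: edges}
If all six forms $f_{kl}$ are non-zero then $\Gamma(R(\hbar))$ is finite over $\C((\hbar))$. Every simple interior zero of $f_{kl}$ is the specialisation of a reduced $\C((\hbar))$-point.
\end{lemma}
\begin{proof}
Work near an interior point $(a,b)$ of $E_{kl}$. The relation $r_{kl}$ determines $b_l/b_k$. The relations $r_{ki}$ and $r_{li}$ are linear in $(a_i,b_i)$, with determinant $\pm a_lb_k(q_{ki}-q_{kl}q_{li})\neq0$, and the same holds with $j$ in place of $i$. The lifts of these five relations therefore define a smooth relative curve over $\C[[\hbar]]$ with special fibre $E_{kl}$. On this curve $a_i,b_i,a_j,b_j$ are divisible by $\hbar$, so the sixth relation becomes $\hbar(f_{kl}+O(\hbar))$.

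It follows that the closure of the generic fibre meets the interior of $E_{kl}$ only in zeros of $f_{kl}$. This closure is proper and flat with finite special fibre, so it is finite. The last statement is Hensel's lemma.
\end{proof}

\subsection{Twenty points with two determinantal structures}
Let $\calX\subset\Gr\times\Gr$ be the determinantal scheme of pairs $(R,R')$ for which
\[
\dim(R\otimes V\cap V\otimes R')\ge4.
\]
Near $(R^\circ,R^\circ)$ this intersection is a vector bundle of rank 4 on $\calX$. An isomorphism from $U$ to one of its fibres is the same thing as a tensor $w\in(R\otimes V\cap V\otimes R')\otimes V$ of full rank in the last factor. Hence, near $w^\circ$, the map
\begin{equation}\label{eq: torsor}
\calW\to\calX,\qquad w\mapsto(R_0,R_1),
\end{equation}
is an open subset of a $\GL_4$-torsor. In particular, it is smooth of relative dimension 16.

\begin{defn}
A pair $(R,R')\in\Gr\times\Gr$ is \emph{good} if $\Gamma(R)$ and $\Gamma(R')$ consist of 20 reduced points $(a_n,b_n)$ and $(b_n,c_n)$ respectively, where the $b_n$ are distinct and the tensors $a_n\otimes b_n\otimes c_n$ are linearly independent.
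\end{defn}

\begin{proposition}\label{prop: count}
The good pairs form a locally closed subset of $\calX$ whose dimension at each of its points is at least 60.
\end{proposition}
\begin{proof}
Let $H$ be the smooth 60-dimensional variety of sets of 20 points in $\PP^3$. Projecting $\Gamma(R)$ to the second factor, and $\Gamma(R')$ to the first, gives two morphisms from open subsets of $\Gr$ to $H$. As $\dim\Gr=60$, their fibre product has dimension at least 60 everywhere. The good pairs form an open subset of it.

For a good pair, the subspace $R\otimes V+V\otimes R'$ of $V^{\otimes3}$ is killed by 20 independent functionals, so it has dimension at most 44. The intersection therefore has dimension at least $48-44=4$.
\end{proof}

\begin{proposition}\label{prop: kummer}
There is a curve of good pairs whose closure contains $(R^\circ,R^\circ)$.
\end{proposition}
\begin{proof}
Identify the indices $0,1,2,3$ with the elements $(0,0),(1,0),(0,1),(1,1)$ of the Klein four-group $B$, and put
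\[
\epsilon(k,m)=(-1)^{k_1m_1+k_2m_2+k_1m_2},\qquad\langle k,m\rangle=\epsilon(k,m)\epsilon(m,k).
\]
Then $\epsilon(k,k)=-1$ for $k\ne0$, and $\langle k,m\rangle=-1$ precisely when $k$ and $m$ are distinct and non-zero. The twisted group algebra with multiplication $\mathbf u_k\mathbf u_m=\epsilon(k,m)\mathbf u_{k+m}$ is the algebra of complex quaternions. Multiplication by a non-zero element $\sum z_n\mathbf u_n$ has rank 2 if $\sum z_n^2=0$, and rank 4 otherwise.

Let $\hbar$ be small and non-zero, and let $\hbar'=\zeta\hbar+O(\hbar^3)$ solve $\hbar^2+\hbar'^2+2\hbar^2\hbar'^2=0$. The vectors $\alpha=(1,\hbar,\hbar,\hbar)$ and $\beta=(1,\hbar',\hbar',\hbar')$ then satisfy
\begin{equation}\label{eq: null}
\sum_n\alpha_n^2\beta_{n+p}^2=0\quad(p\neq0),\qquad\sum_n\alpha_n^2\beta_n^2\ne0.
\end{equation}
We take the four triples $(a,b,c)$ in which $a=b=c$ is a coordinate point, together with the 16 triples with coordinates
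\[
a_m=\psi(m)\alpha_{m+k},\qquad b_m=\psi(m)\epsilon(k,m)\beta_{m+k},\qquad c_m=\psi(m)\langle k,m\rangle\alpha_{m+k},
\]
where $k\in B$ and $\psi$ is a character of $B$. The 20 points $b$ are distinct. Let $R$ and $R'$ be the spaces of tensors that vanish on all of the pairs $(a,b)$ and $(b,c)$ respectively. Both are graded by $B$.

\smallskip\noindent\emph{Step 1: the relations.} On the monomials $x_m\otimes x_{m+p}$ of degree $p$, the 16 pairs $(a,b)$ impose the conditions given by the rows of the matrix
\begin{equation}\label{eq: rows}
\big(\epsilon(k,m)z_{m+k}\big)_{k,m},\qquad z_n=\alpha_n\beta_{n+p}.
\end{equation}
Up to the signs of its rows, this is the matrix of right multiplication by $\sum z_n\mathbf u_n$. By \eqref{eq: null} it has rank 4 for $p=0$ and rank 2 otherwise. The coordinate points impose conditions only for $p=0$. Hence $\dim R=6$. For $R'$ the matrix is $(\epsilon(m,k)z'_{m+k})$ with $z'_n=\beta_n\alpha_{n+p}$. This represents a left multiplication, so $\dim R'=6$ as well.

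\smallskip\noindent\emph{Step 2: the limit.} For $p\ne0$ we have $z_0=\hbar'$ and $z_p=\hbar$, while the other two $z_n$ equal $\hbar\hbar'$. Dividing the rows by $\hbar$, we find that $R$ and $R'$ tend to $R_q$ and $R_{q'}$, where
\[
q_{k,k+p}=\zeta\,\epsilon(k,p),\qquad q'_{k,k+p}=-\zeta\,\epsilon(p,k).
\]
Both agree with \eqref{eq: q} on the indices $1,2,3$, whereas $q_{0n}=\zeta$ and $q'_{0n}=-\zeta$ for $n\neq0$. Rescaling $x_0$ in the first and third tensor factors takes the limit to $(R^\circ,R^\circ)$.

Let $i+j=k+l=p$. The lift of $r_{ij}$ is killed by row $k$ of \eqref{eq: rows}. Taking the coefficient of $\hbar^2$ in this condition shows that $\delta(r_{ij})$ pairs with the limit of that row to give a non-zero multiple of $\epsilon(k,i)-q_{ij}\epsilon(k,j)$. This is non-zero since $q_{ij}=\pm\zeta$. The limit of the row is a multiple of evaluation at an interior point of $E_{kl}$, so $f_{kl}\ne0$. The same argument applies to $R'$. By Lemma \ref{lem: edges}, $\Gamma(R)$ and $\Gamma(R')$ are finite for small $\hbar \neq 0$. Each has length 20, so each consists of the 20 given points and is reduced.

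\smallskip\noindent\emph{Step 3: independence.} Fix $p\in B$ and consider the cubic monomials of degree $p$. After a Fourier transform in $\psi$, we must show that the four functionals
\[
F_k(x_{m_0}\otimes x_{m_1}\otimes x_{m_2})=\epsilon(k,m_1)\langle k,m_2\rangle\,\alpha_{m_0+k}\beta_{m_1+k}\alpha_{m_2+k}\qquad(k\in B)
\]
and the coefficient $F$ of $x_p^{\otimes3}$ are independent. Suppose that $\sum\lambda_kF_k=\lambda F$.

The vectors $g_m=(\epsilon(k,m)\alpha_{m+k}\beta_{m+k})_k$ form an orthogonal basis of $\C^4$ for the standard bilinear form. Evaluating on the monomials $x_m\otimes x_m\otimes x_p$ shows that $(\lambda_k\langle k,p\rangle\alpha_{p+k})_k$ is a multiple of $g_p$. Thus $\lambda_k=\kappa\,\epsilon(p,k)\beta_{p+k}$ for some $\kappa$, and $\lambda=0$ if $\kappa=0$.

Now let $m_0,m_1,m_2$ be the three indices other than $p$, and put $d=p+m_1=m_0+m_2$. Evaluating on the corresponding monomial gives
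\[
\kappa\sum_k\epsilon(p,k)\epsilon(k,m_1)\langle k,m_2\rangle\,\beta_{p+k}\beta_{m_1+k}\alpha_{m_0+k}\alpha_{m_2+k}=0.
\]
Replacing $k$ by $k+d$ multiplies a summand by $\epsilon(d,d)\langle d,p+m_2\rangle=1$. The sum is therefore $2\hbar\hbar'(\pm\hbar\pm\hbar')\neq0$, and so $\kappa=0$.
\end{proof}

\section{Deformations of the twist}\label{sec: deformations}
In this section we construct $\calN$. Weights of tangent vectors at $w^\circ$ are normalised so that $w^\circ$ itself has weight zero. Define
\[
\Xi_{kl}=\{\gamma\in\Z^4:\ \gamma_i=\gamma_j=-1,\ \gamma_k,\gamma_l\ge0,\ \gamma_k+\gamma_l=2\},
\]
and let $\Xi$ be the union of these six sets, so that $|\Xi|=18$. For $\gamma\in\Xi_{kl}$, \eqref{eq: qprops} and the identity $q_{kl}^4=1$ give
\begin{equation}\label{eq: chi}
\chi_k(\gamma)=\chi_l(\gamma)=-q_{kl}^{\gamma_l+1}=:\chi(\gamma).
\end{equation}

\begin{lemma}\label{lem: tangent}
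The $G$-orbit of $w^\circ$ has dimension 58, and
\[
T_{w^\circ}\calW=\frg w^\circ\oplus T_0\oplus\bigoplus_{\gamma\in\Xi}\C\tau_\gamma.
\]
Here $T_0$ is the 3-dimensional space obtained by varying $q_{12},q_{23}$ and $q_{31}$, and $\tau_\gamma$ spans the tangent vectors of weight $\gamma$. For $\gamma\in\Xi_{kl}$, the vector $\tau_\gamma$ deforms only one generator of $R_m$, namely
\begin{equation}\label{eq: firstorder}
r_{ij}\mapsto r_{ij}+\hbar\,\chi(\gamma)^{-m}x_k^{\gamma_k}x_l^{\gamma_l}.
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{eq: torsor} we may work with $\calX$. A tangent vector to $\Gr\times\Gr$ at $(R^\circ,R^\circ)$ is a pair $\delta,\delta'\in\Hom(R^\circ,S^\circ_2)$. It is tangent to $\calX$ if and only if $\delta\otimes1=1\otimes\delta'$ in $\Hom(K^\circ,S^\circ_3)$.

Fix a weight $\gamma$. Its entries have sum zero, and we may assume that they are at least $-1$, since otherwise all of the spaces below vanish. Put $N=\{n:\gamma_n=-1\}$. The weight $\gamma$ parts of $\Hom(V,S_1^\circ)$, $\Hom(R^\circ,S^\circ_2)$ and $\Hom(K^\circ,S^\circ_3)$ have bases indexed by the subsets $I\supseteq N$ of size 1, 2 and 3. The basis element for $I$ sends the Koszul generator indexed by $I$ to $x^\gamma\prod_{n\in I}x_n$. Identify it with the product $\theta_I$ in an exterior algebra on $\theta_0,\dots,\theta_3$. Up to sign, the operations $-\otimes1$ and $1\otimes-$ become multiplication by $\lambda=\sum\theta_n$ and $\mu=\sum\chi_n(\gamma)\theta_n$. The tangent vectors to $\calX$ and to the $\GL(V)^3$-orbit are then given respectively by
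\[
\lambda\wedge\delta=\mu\wedge\delta'\qquad\text{and}\qquad(\delta,\delta')=(\lambda\wedge g_0-\mu\wedge g_1,\ \lambda\wedge g_1-\mu\wedge g_2).
\]
There are no tangent vectors if $|N|=3$, which leaves three cases.

If $N=\{i,j\}$ then $\gamma\in\Xi_{kl}$, the orbit contributes nothing, and the equations are
\begin{equation}\label{eq: two}
\delta=\chi_k(\gamma)\delta',\qquad\delta=\chi_l(\gamma)\delta'.
\end{equation}
By \eqref{eq: chi} they have a 1-dimensional space of solutions. Applying this to each $\rho^m\tau_\gamma$ gives \eqref{eq: firstorder}.

If $N=\{i\}$ then $\gamma=e_k-e_i$ and $\chi_l(\gamma)/\chi_k(\gamma)=\pm\zeta$. Thus $\lambda$ and $\mu$ are independent modulo $\theta_i$, and both spaces have dimension 3.

If $\gamma=0$ then $\lambda=\mu$. The two spaces have dimensions 9 and 6, and $T_0$ is a complement. The orbit in $\calX$ therefore has dimension $12\cdot3+6=42$, and that in $\calW$ has dimension 58.
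\end{proof}

\begin{theorem}\label{thm: component}
Exactly one irreducible component $\calN$ of $\calW$ of dimension at least 76 passes through $w^\circ$. It has dimension 76 and is smooth at $w^\circ$, with
\[
T_{w^\circ}\calN=\frg w^\circ\oplus\bigoplus_{\gamma\in\Xi}\C\tau_\gamma.
\]
\end{theorem}
\begin{proof}
Use the chart $\Hom(R^\circ,S^\circ_2)^2$ on $\Gr\times\Gr$ defined by a monomial complement to $R^\circ$. In it, take a torus-stable linear complement to the tangent space of the orbit that contains $T_0$. Let $\Sigma$ be the completion at the origin of its intersection with $\calX$. Formally near $w^\circ$, the scheme $\calW$ is smooth of relative dimension 58 over $\Sigma$. Propositions \ref{prop: count} and \ref{prop: kummer} show that $\calX$ has dimension at least 60 at $(R^\circ,R^\circ)$, so $\dim\Sigma\ge60-42=18$.

By the implicit function theorem, $\Sigma$ is defined in its tangent space by weight-homogeneous power series with no linear terms. Let $c_\gamma$ be the coordinate along $\tau_\gamma$. The locus $c=0$ consists of the pairs $(R_q,R_q)$ with $q_{ab}=q^\circ_{ab}\exp(\pi_{ab})$ for $a,b\in\{1,2,3\}$. We regard $\pi$ as a skew form on $\Z^4$ with $e_0$ in its radical. It restricts to an arbitrary skew form on the weights of sum zero.

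The equations \eqref{eq: two} are valid for every $q$, so for each $\gamma\in\Xi_{kl}$ one of the defining equations of $\Sigma$ has the form
\[
h_\gamma=(\text{unit})\cdot\big(\chi_k(\gamma)-\chi_l(\gamma)\big)c_\gamma+O(c^2).
\]
After rescaling, its quadratic part is $\ell_{kl}(\pi)c_\gamma+Q_\gamma(c)$, where
\[
\ell_{kl}(\pi)=\pi(e_k-e_l,\ e_k+e_l-e_i-e_j).
\]
By homogeneity, no monomial of $Q_\gamma$ is divisible by $c_\gamma$. Put $v_a=e_0+e_a-e_b-e_c$ for $\{a,b,c\}=\{1,2,3\}$. Up to scalars, the six forms $\ell_{kl}$ are $\pi(v_a,v_b)\pm\pi(v_a,v_c)$. Hence any four of them span the 3-dimensional space of linear forms in $\pi$.

Let $C\subset\C^{21}$ be the scheme defined by these 18 quadrics. It contains the tangent cone of $\Sigma$, so it has a component $C'$ of dimension at least 18. If the coordinates $c_\gamma$ vanished on $C'$ for all $\gamma$ in three of the sets $\Xi_{kl}$, we would have $\dim C'\le12$. Thus at least four of the forms $\ell_{kl}$ are rational functions of $c$ on $C'$, and so is $\pi$. It follows that $C'$ has dimension 18 and dominates the space of all $c$.

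For distinct $\gamma,\gamma'\in\Xi_{kl}$ we conclude that $c_{\gamma'}Q_\gamma=c_\gamma Q_{\gamma'}$ identically. Then $c_\gamma$ divides $Q_\gamma$, whence $Q_\gamma=0$. Thus the only component of $C$ of dimension at least 18 is the linear space $\pi=0$, and $C$ is generically reduced along it.

This shows that $\Sigma$ has dimension 18 and multiplicity 1. It therefore has a single 18-dimensional component, which again has multiplicity 1. By Nagata's theorem \cite[Theorem 40.6]{Nag}, a complete local domain of multiplicity 1 is regular. The component is thus smooth, with tangent space $\pi=0$.
\end{proof}

By an \emph{arc} we will mean a morphism $\Spec\C[[\hbar]]\to\calN$, centred at $w^\circ$, whose tangent vector has the form $\sum c_\gamma\tau_\gamma$. It is \emph{general} if $c$ is general and the morphism is dominant. Such arcs exist because $\calN$ is smooth at $w^\circ$. For a general arc, \eqref{eq: firstorder} shows that for every $m$ each of the forms $f_{kl}$ attached to $R_m$ has two simple interior zeros.

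\begin{corollary}\label{cor: generic}
\begin{itemize}
\item[(i)] For general $w\in\calN$, the algebra $A(w)$ has exactly 20 point modules and the $G$-orbit of $w$ has codimension 15 in $\calN$.
\item[(ii)] Suppose that an arc has a non-zero coordinate $c_\gamma$ with $\gamma\in\Xi_{kl}$ for each pair $k,l$. Then $\calW$ is smooth at the generic point of the arc.
\end{itemize}
\end{corollary}
\begin{proof}
By Propositions \ref{prop: count} and \ref{prop: kummer} and the uniqueness of $\calN$, the pair $(R_0,R_1)$ is good for general $w\in\calN$. Applying Lemma \ref{lem: edges} to a general arc shows that every $\Gamma_m$ is finite, so Lemma \ref{lem: periodic} gives the number of point modules.

For the tensors coming from Proposition \ref{prop: kummer}, the identity component of the stabiliser fixes a projective frame in each of the first three factors. It therefore consists of scalars and has dimension 3. The general orbit thus has dimension 61, which proves (i).

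For (ii), move the arc into $\Sigma$. Along it the gradient of $h_\gamma$ with respect to $\pi$ is $\hbar c_\gamma\ell_{kl}+O(\hbar^2)$. These gradients have rank 3, so the tangent space to $\calW$ at the generic point of the arc has dimension at most $79-3=76$.
\end{proof}

\section{The centre}\label{sec: centre}
The main result of this section is the following.

\begin{theorem}\label{thm: centre}
There is a $G$-stable open set $\calN'\subset\calN$ containing $w^\circ$ such that, for every $w\in\calN'$:
\begin{itemize}
\item[(i)] $w$ is regular;
\item[(ii)] the centre of $A=A(w)$ is $Z=\C[X_0,\dots,X_3,y]/(F)$, where the generators lie in $A_4$ and $F$ is a quartic form, and $Y=\Proj Z$ has rational singularities;
\item[(iii)] $A$ is a finite free module over $\C[X_0,\dots,X_3]$;
\item[(iv)] $D=1_0A1_0$ is a domain, the associated sheaf $\calA$ on $Y$ is a maximal order of degree 4, and $\qgr A\simeq\coh(\calA)$.
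\end{itemize}
\end{theorem}

We begin with two facts about the undeformed algebra.

\begin{lemma}\label{lem: derivations}
\begin{itemize}
\item[(i)] Every $Z^\circ$-linear derivation of $A^\circ$ is inner.
\item[(ii)] Let $\{-,-\}$ be a skew biderivation of $Z^\circ$ of degree zero. Then there is a skew form $\pi$ on $\C^4$ such that $\{z,z'\}=\pi(\alpha,\alpha')zz'$ whenever $z$ and $z'$ have weights $\alpha$ and $\alpha'$.
\end{itemize}
\end{lemma}
\begin{proof}
On the Azumaya locus, such a derivation is the commutator with a unique section of reduced trace zero. The complement of that locus has codimension 2 and $A^\circ$ is a Cohen--Macaulay module, so the section lies in $A^\circ$. This proves (i).

The variety $\Spec Z^\circ$ is the quotient of $\C^4$ by a finite diagonal group that contains no reflections. The bracket therefore lifts to an invariant quadratic bivector field on $\C^4$. A weight occurring in this field lies in $L$, has sum zero, and has at most two negative entries, each equal to $-1$. The only such weight is $0$, which proves (ii).
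\end{proof}

The bracket used in the next proof is the usual one on the centre of a deformation \cite{Hay}.

\begin{proposition}\label{prop: lift}
Let $\bA$ be the $\C[[\hbar]]$-algebra defined by a general arc. Then $X_0,\dots,X_3$ and $y$ lift to central elements of $\bA$.
\end{proposition}
\begin{proof}
The algebra $\bA$ is flat by Lemma \ref{lem: flat}. If the statement fails, there is a largest $N\ge1$ such that all five elements have lifts that are central modulo $\hbar^N$. Every homogeneous $z\in Z^\circ$ then has such a lift $\tilde z$, and $\hbar^{-N}[\tilde z,-]$ reduces to a derivation $\partial_z$ of $A^\circ$. The formula $\{z,z'\}=\partial_z(z')$ is skew-symmetric, and hence independent of the choice of lifts. It defines a biderivation of $Z^\circ$. Let $\pi$ be the form given by Lemma \ref{lem: derivations}(ii). We claim that $\pi=0$.

Fix $k\ne l$, and let $\xi$ be the derivation of $A^\circ$ with $\xi(x_n)=\pi(4e_k,e_n)x_n$. The derivations $\partial_{X_k}$ and $X_k\xi$ agree on $Z^\circ$, so they differ by the commutator with an element of degree 4.

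By Lemmas \ref{lem: periodic} and \ref{lem: edges} there is a sequence $(p_m)$ of period 4 in $\PP(U)(\C[[\hbar]])$ that satisfies the relations and specialises to interior points of $E_{kl}$. It defines a homomorphism $\varphi:\bA\to M_4(\C[[\hbar]])$, which sends the arrow $x$ at the vertex $m$ to $x(p_m)$ times the $(m,m+1)$ matrix unit. Elements of degree 4 are sent to diagonal matrices. Thus, for any $z\in\bA_4$, the matrix $\varphi([z,x])$ is a scalar multiple of $\varphi(x)$, and the scalar is the same for all arrows $x$ at the vertex $0$.

Modulo $\hbar$, this property passes to $\partial_{X_k}$ and then to $X_k\xi$. The reduction of $\varphi(X_k)$ is invertible, and those of $\varphi(x_k)$ and $\varphi(x_l)$ are non-zero. Hence $\pi(e_k,e_l)=\pi(e_k,e_k)=0$, proving the claim.

Each $\partial_z$ is now $Z^\circ$-linear, so it equals $[u,-]$ for some $u\in A^\circ$. If $\tilde u$ lifts $u$ then $\tilde z-\hbar^N\tilde u$ is central modulo $\hbar^{N+1}$. This contradicts the choice of $N$.
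\end{proof}

\begin{proofof}{Theorem \ref{thm: centre}}
Let $\calO$ be the local ring of $\calN$ at $w^\circ$ and let $A_\calO$ be the universal algebra, which is flat by Lemma \ref{lem: flat}. Its centre in a given degree is the kernel of a map of finite free $\calO$-modules. In degree 4 this kernel has dimension 5 at the closed point, and at least 5 at the generic point by Proposition \ref{prop: lift}. It is therefore a direct summand, with a basis $X_0,\dots,X_3,y$ that lifts the one in Lemma \ref{lem: toric}.

In degree 16 the centre has generic rank at most $\dim Z_{16}^\circ=69$. The 69 quartic monomials other than $y^4$ span a direct summand of this rank, so $y^4$ is a combination of them. This gives a quartic relation $F$ that is monic in $y$.

By flatness and Nakayama's lemma, $A_\calO$ is finite and free over $\calO[X_0,\dots,X_3]$. The complexes \eqref{eq: koszul} are exact complexes of finite modules over that ring. Both statements spread out to a neighbourhood of $w^\circ$, which gives (i) and (iii).

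The variety $Y^\circ$ is a finite quotient of $\PP^3$. After shrinking the neighbourhood we may therefore assume that the hypersurface $F=0$ is irreducible and normal, with rational singularities \cite{Elk}. Write $Z'$ for its coordinate ring. By Lemma \ref{lem: toric}(ii) and properness, we may also assume that $A$ is Azumaya over $\Proj Z'$ outside a closed set of dimension at most 1. Since $A$ is finite and torsion-free over the normal domain $Z'$, its centre equals $Z'$. This proves (ii). We take $\calN'$ to be the union of the $G$-translates of this neighbourhood.

Every finitely generated graded $A$-module has a finite resolution by shifts of the modules $1_mA$. Its rank over $\C[X_0,\dots,X_3]$ is thus a multiple of 256. It follows that a non-zero homogeneous endomorphism of the torsion-free module $1_0A$ is injective, so $D$ is a domain. It has rank 16 over $Z$, and it is reflexive and Azumaya in codimension 1. Hence $\calA$ is a maximal order of degree 4. Finally, every path of length at least 3 meets the vertex $0$, so $M\mapsto M1_0$ induces an equivalence $\qgr A\simeq\qgr D\simeq\coh(\calA)$.
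\end{proofof}

\begin{proofof}{Theorem \ref{thm: A}}
Combine Theorems \ref{thm: component} and \ref{thm: centre} with Corollary \ref{cor: generic}(i). For the statement about cubics, note that $1_0A_3$ has dimension 20. As $(R_0,R_1)$ is good, evaluation at the 20 point modules maps it onto $\C^{20}$, and is therefore injective.
\end{proofof}

\section{The Brauer class}\label{sec: brauer}
We now prove Theorem \ref{thm: B}, by studying the modules $M_P$ of \S\ref{subsec: twist} along a general arc. Let $\bD=1_0\bA1_0$ and $D^\circ=\bD/\hbar\bD$. Let $\mathbb K$ be an algebraic closure of $\C((\hbar))$, with valuation ring $\fro$ and maximal ideal $\frm$.

A point $P\in Y_{\mathbb K}$ specialises to a point $\bar P\in Y^\circ$. We choose $k$ with $X_k(\bar P)\ne0$, and lift both points to the affine cone by setting $X_k=1$. Any submodule of $M_P$ contains a $\bD$-stable $\fro$-lattice. Comparing characters shows that the composition factors of the reduction of this lattice are among those of $M_{\bar P}$, counted with multiplicity.

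Consider the elements
\[
u=x_ix_k^3,\qquad v=x_jx_k^3,\qquad g=x_lx_k^3
\]
of $\bD$. In $D^\circ$ we have $uv=t\,vu$ with $t=\pm\zeta$. Moreover $uvg$ is a multiple of the central element $X_k^2y$, so $u$ commutes with $vg$. We may therefore define $E,E'\in\bD$ by
\begin{equation}\label{eq: EE}
uv-t\,vu=\hbar E,\qquad ug-t^{-1}gu=\hbar E'.
\end{equation}

\begin{lemma}\label{lem: characters}
Suppose that $X_i$ and $X_j$ vanish at $\bar P$. Then $M_{\bar P}$ is the sum of four 1-dimensional modules $\varphi_s$, which kill every monomial involving $x_i$ or $x_j$ and satisfy $\varphi_s(g)=s$. Here $s$ runs over the fourth roots of a fixed non-zero multiple of $X_l(\bar P)$, counted with multiplicity. Furthermore
\[
\varphi_s(E)=b_0+b_1s+b_2s^2,
\]
where $b_0,b_1,b_2$ are non-zero constants.
\end{lemma}
\begin{proof}
The monomials involving $x_i$ or $x_j$ span an ideal of $D^\circ$ that is nilpotent over $\bar P$. When $X_k=1$ the quotient is generated by $g$, and $g^4$ is a non-zero multiple of $X_l$. The reduced traces of $g$, $g^2$ and $g^3$ vanish because their weights are not in $L$. This determines $M_{\bar P}$.

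To compute $E$ modulo $\hbar$, reorder the word $uv$ to $vu$. This uses $r_{ij}$ once, and $r_{ik}$ and $r_{jk}$ several times. The corrections coming from $r_{ik}$ and $r_{jk}$ still involve $x_j$ and $x_i$ respectively, so they are killed by $\varphi_s$. By \eqref{eq: firstorder}, the correction from $r_{ij}$ shows that $b_n$ is a non-zero multiple of $c_\gamma$, where $\gamma\in\Xi_{kl}$ has $\gamma_l=n$.
\end{proof}

\begin{proposition}\label{prop: finite}
The order $\calA_{\mathbb K}$ is Azumaya outside a finite subset of $Y_{\mathbb K}$.
\end{proposition}
\begin{proof}
Suppose that $M_P$ is not simple. Then $\bar P$ lies on one of the six lines, say $X_i=X_j=0$. Assume that $X_l(\bar P)\ne0$, and let $M$ be a proper non-zero summand of $M_P$. The factors of its reduction are the modules $\varphi_{\eta s}$, for some $s\neq0$ and for $\eta$ in a proper non-empty set $J$ of fourth roots of unity.

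From \eqref{eq: EE} we obtain $[u,vg]=\hbar(Eg+t\,vE')$. Thus $Eg+t\,vE'$ has trace zero on $M$. Reducing modulo $\frm$ gives
\[
\sum_{n=1}^3b_{n-1}s^n\sum_{\eta\in J}\eta^n=0.
\]
Since $J$ is proper and non-empty, at least one of the three inner sums is non-zero. There are therefore only finitely many possibilities for $s$, and so for $\bar P$. A curve in $Y_{\mathbb K}$ specialises to a curve in $Y^\circ$, and the result follows.
\end{proof}

\begin{proposition}\label{prop: nodoubles}
No module $M_P$ has the form $M\oplus M$.
\end{proposition}
\begin{proof}
Suppose otherwise. Then $M_{\bar P}$ has repeated factors, so by Lemma \ref{lem: characters} the coordinates $X_i,X_j$ and $X_l$ all vanish at $\bar P$. We regard $u,v$ and $E$ as $2\times2$ matrices acting on $M$. Their traces are one half of the corresponding reduced traces at $P$. By Lemma \ref{lem: characters},
\begin{equation}\label{eq: trE}
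\tr E\equiv2b_0,\qquad\det E\equiv b_0^2\pmod\frm.
\end{equation}

The reduced traces of $u$ and $u^2$ vanish in $D^\circ$, since their weights are not in $L$. In particular $\tr u\in\hbar\fro$. The reduced trace is defined equivariantly over $\calN'$, so the coefficient of $\hbar$ in $\Trd(u^2)$ is a sum of terms of weights $2e_i+6e_k+\gamma$ with $\gamma\in\Xi$. None of these is equal to $8e_k$, so this coefficient vanishes at $\bar P$. Thus $\tr u^2\in\hbar\frm$, and hence $\det u\in\hbar\frm$. The same statements hold for $v$.

Taking traces in \eqref{eq: EE} gives $(1-t)\tr(uv)=\hbar\tr E$. Taking determinants, and using $t^2=-1$, gives
\[
\hbar^2\det E=-t\big(\tr(uv)^2-\tr(u^2v^2)\big).
\]
By the Cayley--Hamilton theorem,
\[
\tr(u^2v^2)=\tr u\,\tr v\,\tr(uv)-(\tr u)^2\det v-(\tr v)^2\det u+2\det u\det v\in\hbar^2\frm.
\]
Since $(1-t)^2=-2t$, we conclude that $\det E\equiv\frac12(\tr E)^2\equiv2b_0^2$ modulo $\frm$. This contradicts \eqref{eq: trE}, because $b_0\ne0$.
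\end{proof}

\begin{proofof}{Theorem \ref{thm: B}}
Let $\alpha$ be the Brauer class of $\calA$ over the function field. We first show that $2\alpha\ne0$ over $\mathbb K$. If not, then $2\alpha$ vanishes over a finite extension of $\C((\hbar))$. After this base change, the local ring of the total space at the generic point of $Y^\circ$ is a discrete valuation ring over which $\calA$ is Azumaya. The Brauer group of this ring embeds in that of its fraction field. Hence $2\alpha$ also vanishes on $Y^\circ$, contradicting Lemma \ref{lem: toric}(ii).

The arc is dominant, and a very general fibre of a family is isomorphic as an abstract scheme to the geometric generic fibre. Thus for very general $w$ the class $\alpha$ has order 4, and the conclusions of Propositions \ref{prop: finite} and \ref{prop: nodoubles} hold for $Y$. As $A$ has finite global dimension, $Y$ is smooth wherever $\calA$ is Azumaya. In particular, its singularities are isolated.

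Let $P\in Y$ and write $M_P=\bigoplus_nM_n^{\oplus d_n}$, where the $M_n$ are distinct simple modules. We have $\sum d_n\dim M_n=4$, so Proposition \ref{prop: nodoubles} shows that the integers $d_n$ have no common factor. Over the henselisation $\calO_{Y,P}^h$, a primitive idempotent for $M_n$ lifts to an idempotent of reduced trace $d_n$. The index of $\alpha$ over the fraction field of $\calO^h_{Y,P}$ therefore divides every $d_n$, and so $\alpha$ splits over that field.

Now consider a prime divisor on $\widetilde Y$. If its image meets the Azumaya locus then $\alpha$ is unramified along it. Otherwise its image is a point $P$, and $\calO_{Y,P}^h$ embeds in the henselisation of the local ring of the divisor. Again the residue of $\alpha$ vanishes. By purity, $\alpha\in\Br(\widetilde Y)$. Since $Y$ has rational singularities we have $H^2(\widetilde Y,\calO)=0$, so $\Br(\widetilde Y)$ is the torsion subgroup of $H^3(\widetilde Y,\Z)$. This group vanishes for stably rational varieties \cite{AM}.

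It remains to count moduli. By Corollary \ref{cor: generic}(i), it suffices to show that a first-order deformation of $A$ along $\calN$ is trivial if the induced deformation of the graded ring $Z$ is trivial. Let $\Omega\subset\Spec Z$ be the Azumaya locus. The first-order deformations of $A|_\Omega$ over a fixed centre are classified by $H^1(\Omega,A/Z)$, which is a summand of $H^1(\Omega,A)$. The complement of $\Omega$ has codimension at least 3 and $A$ is Cohen--Macaulay, so $H^1(\Omega,A)=0$ and $H^0(\Omega,A)=A$. The deformation is thus trivial over $\Omega$, compatibly with the grading. Taking global sections trivialises it over $\Spec Z$.
\end{proofof}

\begin{rem}
We expect a general $Y$ to have exactly 30 nodes, three specialising to the interior of each line of $Y^\circ$ and three to each vertex. This would agree with Theorem \ref{thm: B}, since quartic threefolds have 45 moduli. We have not proved this statement.
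\end{rem}

\section{Connected graded algebras}\label{sec: graded}
We finish by considering the fixed points of $\rho$. This map preserves $\calW$ and fixes $w^\circ$, so it preserves $\calN$ by Theorem \ref{thm: component}. The fixed locus of a finite group is smooth at any point where the ambient variety is smooth. Hence a unique component $\calM$ of $\calN^\rho$ passes through $w^\circ$, and its tangent space is $(T_{w^\circ}\calN)^\rho$.

By \eqref{eq: firstorder} we have $\rho\tau_\gamma=\chi(\gamma)^{-1}\tau_\gamma$, and \eqref{eq: chi} shows that $\chi(\gamma)=1$ for exactly nine weights $\gamma\in\Xi$. To first order, the corresponding algebras have the relations
\begin{equation}\label{eq: gradedrelns}
x_bx_c-\zeta x_cx_b=\hbar(\lambda_ax_a^2+\mu_ax_0^2),\qquad x_0x_a+x_ax_0=\hbar\,\nu_ax_bx_c,
\end{equation}
where $(a,b,c)$ runs over the cyclic permutations of $(1,2,3)$. The identity component of the stabiliser of $R^\circ$ in $\GL(V)$ is the diagonal torus. Thus $(\frg w^\circ)^\rho=\mathfrak{gl}(V)w^\circ$ has dimension 13, and $\dim\calM=22$.

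\begin{proofof}{Theorem \ref{thm: C}}
For $w\in\calM\cap\calN'$, Theorem \ref{thm: centre} shows that $S(w)$ is a noetherian quantum $\PP^3$ that satisfies a polynomial identity. A connected graded noetherian PI algebra of finite global dimension is an Auslander regular, Cohen--Macaulay domain \cite{SZ}.

Choose an arc that dominates $\calM$, with general coefficients in \eqref{eq: gradedrelns}. All six forms $f_{kl}$ are non-zero, and $f_{01},f_{02},f_{03}$ have simple interior zeros. By Lemma \ref{lem: edges} the point scheme of the general member is finite.

We claim that the graded automorphism group of the general member is finite modulo scalars. Otherwise there is an endomorphism $\xi(\hbar)$ of $V$ whose derivation preserves the relations along the arc, and for which $\xi(0)$ is not a scalar. Then $\xi(0)$ is diagonal. A connected group fixes every point of a finite scheme, so $\xi(0)$ fixes an interior point of each of $E_{01},E_{02}$ and $E_{03}$. This forces it to be a scalar, proving the claim. The general $\GL(V)$-orbit in $\calM$ therefore has dimension 16, and the family has 6 moduli.

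Let $w\in\calM$ be general and consider any family of quantum $\PP^3$'s through $S(w)$. Its members have twisted superpotentials, and the twists form a family of automorphisms that is the identity at $w$. By the claim, the group scheme of automorphisms modulo scalars is unramified at this point. The twists are thus scalars nearby. A scalar twist is a fourth root of unity, so it is equal to 1, and the superpotentials lie in $\calW^\rho$. By Corollary \ref{cor: generic}(ii), $\calW$ and $\calN$ coincide near $w$. The family is therefore locally contained in $\calM$, and so $\calM$ gives an irreducible component.

Finally, let $\sigma$ exchange the two factors of $V\otimes V$. The relations of a graded Clifford algebra, and those of the algebras in \cite{Dav}, span a $\sigma$-stable subspace. If $S(w)$ has the same $\Z$-algebra as such an algebra, as any Zhang twist does, then there is a non-zero endomorphism $\phi$ of $V$ with
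\[
(1\otimes\phi)\,\sigma(R_0)\subseteq R_1.
\]
This condition is linear in $\phi$, so it suffices to exclude it at $w^\circ$, where we may assume that $\phi$ is a weight vector. If $\phi$ is not diagonal then some monomial lies in $R^\circ$, which is false. If $\phi$ is diagonal then its entries satisfy $\phi_k=q_{kl}^2\phi_l$. Since $(q_{ij}q_{jk}q_{ki})^2=-1$, this forces $\phi=0$.
\end{proofof}

\end{document}
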